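\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}

\title[Rupture of thin films with $n>2$]{On finite time rupture of thin films with mobility exponent larger than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We consider the thin film equation
\[
\p_t h+\p_x(h^n\,\p_x^3h)=0
\]
with periodic boundary conditions and no forcing. Positive solutions are known to stay positive if $n\ge 7/2$, and the rupture scenarios proposed so far require $n<2$. We prove that $2$ is not the critical exponent. For a sequence of exponents $n>2$ there are smooth positive solutions whose minimum reaches zero in finite time. The singularity is asymptotically self-similar. Its profile is made of two slowly varying parabolas joined by an advancing front, and it exists because two exponentially small capillary waves can be made to cancel.
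\end{abstract}

\maketitle

\section{Introduction}

In the lubrication approximation, the thickness $h$ of a viscous layer driven by surface tension obeys a degenerate fourth order equation with mobility $h^n$. The value $n=1$ describes a neck in a Hele-Shaw cell \cite{CDGKSZ93}, the value $n=2$ a film dominated by Navier slip, and $n=3$ a film without slip \cite{ODB97}. There is no maximum principle. A basic question is for which $n$ a positive film can rupture, that is, reach zero thickness in finite time.

Bernis and Friedman \cite{BF90} excluded rupture for $n\ge4$, and this was extended to $n\ge7/2$ in \cite{BBDK94,BBD95}. When the film is drained through the boundary, finite time rupture was proved for $n<1/2$ in \cite{BBD95}. For $n=1$, Constantin, Elgindi, Nguyen and Vicol \cite{CENV18} proved that a large boundary pressure causes pinch off in finite or infinite time. Without forcing, Hilder and Jansen \cite{HJ26} recently proved finite time rupture for $0<n<1$. Numerical and formal studies \cite{BBDK94,ABB96,KB25} find touchdown for $n<2$, under increasingly exceptional circumstances as $n$ approaches $2$; see the account in \cite[Section 1.3]{HJ26}.

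We know of no rupture scenario, even a formal one, for $n\ge2$. There is a reason to expect none. A parabolic neck of width $\ell$ and fixed curvature evolves on the time scale $\ell^{4-2n}$, which does not tend to zero with $\ell$ when $n\ge2$. It is therefore natural to conjecture that the supremum $n_*$ of the exponents which allow rupture equals $2$. In this paper we disprove this conjecture (see Theorem~\ref{main} below).

One step of our proof resembles the relaxation argument of \cite{CENV18}. There, vanishing dissipation forces a profile to consist of parabolas, and the quantity $h\p_x^2h-\frac12(\p_xh)^2$ forces them to meet zero at zero angle. We use this quantity, with the logarithm of the similarity variable in place of time. At $n=2$ the square of the same quantity is a dissipation rate for the profile equation, and bounded orbits relax to zero angle parabolas. For $n$ near $2$ the parabola drifts slowly, loses its stability, and relaxes to a new parabola. We show that the second parabola can be continued to infinity.

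We study
\begin{equation}\label{tfe}
\p_th+\p_x(h^n\p_x^3h)=0,\qquad x\in\T=\R/2\pi\mathbb Z.
\end{equation}
Let $0<\gamma<4/n$, and put
\begin{equation}\label{lambda}
\eta=4-n\gamma,\qquad \lambda(t)=\big(\eta(T-t)\big)^{1/\eta}.
\end{equation}
The function $\lambda^\gamma H(x/\lambda)$ solves the equation on the line if and only if
\begin{equation}\label{prof}
(H^nH''')'+yH'-\gamma H=0 .
\end{equation}
We call a positive solution of \eqref{prof} \emph{admissible} if, as $y\to\infty$,
\begin{equation}\label{adm}
y^{-\gamma}H(y)\ \text{has a finite positive limit},\qquad H^{(k)}(y)=O(y^{\gamma-k})\quad\text{for all }k.
\end{equation}

\begin{theo}[\bf Self-similar profiles]\label{profiles}
There are sequences $n_j>2$ and $\gamma_j<4/n_j$, both tending to $2$, such that for $(n,\gamma)=(n_j,\gamma_j)$ equation \eqref{prof} has a smooth, even, positive and admissible solution on $\R$.
\end{theo}

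These profiles are unbounded. By localizing them we obtain our main result.

\begin{theo}[\bf Finite time rupture for $n>2$]\label{main}
Let $n,\gamma,H$ be as in Theorem~\ref{profiles}. There are $T\in(0,\infty)$ and a smooth, even, positive solution of \eqref{tfe} on $\T\times[0,T)$ such that
\[
C^{-1}\big(|x|+\lambda(t)\big)^\gamma\le h(x,t)\le C\big(|x|+\lambda(t)\big)^\gamma,\qquad |x|\le\pi,
\]
and $\lambda^{-\gamma}h(\lambda y,t)\to H(y)$ locally uniformly as $t\nearrow T$. In particular $h(0,t)\to0$, and $n_*>2$.
\end{theo}

\begin{rema}
The solutions satisfy $\p_xh=\p_x^3h=0$ at $\pm\pi$, so they also solve the no-flux problem on an interval. As functions of one coordinate, they give rupture on the torus of any dimension. The time scale argument above does not apply to them, because the curvature of the neck grows like $\lambda^{\gamma-2}$.
\end{rema}

\begin{rema}
The construction imposes two conditions on $(n,\gamma)$. It gives a sequence of exponents and not an interval. It does not decide the case $n=2$ or the value of $n_*$, and we make no claim of stability.
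\end{rema}

Several tools come from elsewhere. Delayed loss of stability and its analysis in complex time are due to Shishkova \cite{Shi73} and Neishtadt \cite{Nei87}. The sign rules in Section~\ref{sec:limit} are those of monotone cyclic feedback systems \cite{MPS90}. The function $\Phi$ below is the flux of the entropy $h^{3/2-n}$ of \cite{BBDK94,BBD95}. The localization follows the scheme of finite codimensional stability, as in \cite{CRS19}.

Throughout, $s=\log y$ and a dot denotes $d/ds$. The letter $C$ denotes constants which may change from line to line. Decimal numbers come from evaluating elementary functions; no step relies on a numerical solution of a differential equation.

\section{A limiting problem}\label{sec:limit}

In this section $n=\gamma=2$. For $y>0$ we set
\[
B=\frac{H''}2,\qquad G=\frac{H'}{2y},\qquad F=\frac H{y^2},\qquad M=\frac{H^2H'''+yH}{y^3}.
\]
Equation \eqref{prof} says that $(y^3M)'=3H$. It is equivalent to the autonomous system
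\begin{equation}\label{chain}
\dot B=\frac{M-F}{2F^2},\qquad \dot G=B-G,\qquad \dot F=2(G-F),\qquad \dot M=3(F-M),
\end{equation}
which we consider for $F,M>0$. The equilibria $B=G=F=M=c$ correspond to $H=cy^2$; we speak of \emph{the parabola $c$}. The differences $a=B-G$, $b=G-F$, $f=F-M$ solve
\begin{equation}\label{abf}
\dot a=-a-\tfrac z2f,\qquad \dot b=a-2b,\qquad \dot f=2b-3f,\qquad z=F^{-2}.
\end{equation}
The characteristic equation of this linear system is
\begin{equation}\label{char}
(\nu+1)(\nu+2)(\nu+3)+z=0.
\end{equation}
For $z>z_c:=2/(3\sqrt3)$ we write $z=m^3-m$ with $m>2/\sqrt3$. The roots are then
\begin{equation}\label{roots}
\nu_1=\tfrac m2-2-i\sqrt{\tfrac34m^2-1},\qquad \nu_2=\overline{\nu_1},\qquad \nu_3=-m-2 .
\end{equation}
Thus the line of parabolas attracts where $z<60$. If $c^{-2}>60$, the parabola $c$ has a two dimensional unstable manifold on which orbits spiral. We denote by $W(c)$ this manifold without the equilibrium. On it $y^3M=3\int_0^yH$.

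\begin{theo}[\bf Relaxation from one parabola to another]\label{connect}
Let $0<c\le0.027$. There is a continuous family of orbits in $W(c)$, indexed by $\tau\in[\tau_0,\tau_1]$, which converge to parabolas $c_\tau\ge0.36$. The function $c_\tau$ is continuous, and
\[
c_{\tau_0}\le0.645,\qquad c_{\tau_1}\ge0.69 .
\]
When $c_\tau\le1$, the convergence is tangent to the eigenplane of $\nu_1,\nu_2$.
\end{theo}

\subsection{Dissipation}
Let
\[
Z=HH''-\tfrac12H'^2=2y^2(BF-G^2),\qquad w=(\sqrt H)'.
\]
Then
\begin{equation}\label{Zw}
w'=\frac Z{2H^{3/2}},\qquad Z'=HH'''=\frac{y^3M}H-y .
\end{equation}
Both
\[
\Phi=2w^3+\frac{3Zw}{2H}+\frac{Z'-2y}{2\sqrt H}\qquad\text{and}\qquad \Lambda=B-\frac1{6M}
\]
are functions of $(B,G,F,M)$. Differentiation gives
\begin{equation}\label{lyap}
\Phi'=\frac{3Z^2}{4H^{5/2}},\qquad \dot\Lambda=\frac{f^2(M+F)}{2F^2M^2}.
\end{equation}
At the parabola $c$ their values are $2c^{3/2}-c^{-1/2}$ and $c-1/(6c)$.

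It follows that \emph{an orbit with a nonempty $\omega$-limit set converges to a parabola}. Indeed, $\Lambda$ is constant on that set, so $f$ vanishes there, and then so do $b$ and $a$. The value of $\Lambda$ determines the parabola.

\begin{lemm}\label{Zlower}
On $W(c)$ we have $Z\ge-y^2/4$.
\end{lemm}
\begin{proof}
Consider a maximal interval on which $Z<0$, with left endpoint $y_1\ge0$. Then $Z(y_1)=0$, and $\sqrt H$ is concave on the interval. Concavity gives $3\int_{y_1}^yH\ge(y-y_1)H(y)$. By \eqref{Zw}, $Z'\ge-y_1$. Hence $Z\ge-y_1(y-y_1)\ge-y^2/4$.
\end{proof}

\subsection{Oscillation}
Let $\mathcal K$ be the union of $\{a\ge0,\ b\le0,\ f\ge0\}$ and its negative. This cone is invariant under \eqref{abf} as $s$ decreases. Orbits of $W(c)$ spiral as $s\to-\infty$, so they never meet $\mathcal K$. Therefore, on $W(c)$,
\begin{equation}\label{signs}
b=0\ \Rightarrow\ af<0,\qquad\qquad f=0\ \Rightarrow\ ab>0.
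\end{equation}
In particular the zeros of $b$ and $f$ are simple. We call a local maximum of $F$ a \emph{crest}. At a crest, $B<G=F$ and $M<F$.

The eigenvector of $\nu_3$ lies in the interior of $\mathcal K$. Suppose that $z\to z_\infty\in(z_c,\infty)$ along an orbit of $W(c)$, and let $\alpha_j$ be the coordinates of $(a,b,f)$ in the eigenbasis at $z_\infty$. Then $\alpha_3/\alpha_1$ is bounded. Since $\nu_3<\re\nu_1$, we obtain
\begin{equation}\label{tangent}
\alpha_3/\alpha_1\to0,\qquad \dot\alpha_1/\alpha_1\to\nu_1(z_\infty).
\end{equation}

\begin{lemm}\label{relax}
If $F\le1$ along an orbit of $W(c)$, then the orbit has no last crest, and it converges to a parabola $c'\ge60^{-1/2}$.
\end{lemm}
\begin{proof}
Suppose there is a last crest. Then $F$ is eventually monotone. If its limit is positive, the orbit is global and \eqref{tangent} produces further crests. So $F$ decreases to zero, and eventually $b<0$. Then $f$ has eventually a fixed sign. This sign is negative, since otherwise $F>M$ with $M$ increasing. Hence $B$ increases and $G$ is bounded below.

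If the orbit is global, then $M\to0$, and $B\to\infty$ because $\Lambda$ increases. If it ends at $s^*<\infty$, then $M$ is bounded away from zero and $F\le C(s^*-s)$, so that $\dot B\ge C^{-1}(s^*-s)^{-2}$ near $s^*$. In both cases $G\to\infty$, which contradicts $G<F$.

The lower bound on $\Lambda$ confines the crests to a compact set. They cannot accumulate at a finite $s$, because the zeros of $b$ are simple. So the orbit is global and converges to a parabola. By \eqref{tangent}, $\re\nu_1\le0$ there.
\end{proof}

\subsection{Trapping}
\begin{lemm}\label{trap}
If an orbit of $W(c)$ has a crest of height $F_*\ge0.645$, then it converges to a parabola $c'$ with
\[
F_*-\frac{13}{72F_*}\le c'\le F_* .
\]
\end{lemm}
\begin{proof}
Place the crest at $y=1$. By Lemma~\ref{Zlower}, $B\ge F_*-1/(8F_*)$ there. The same lemma shows that $H''>0$ wherever $y\le1$ and $H'\ge2F_*$. Since $H'(1)=2F_*$, we get $H'<2F_*$ on $(0,1)$. Thus $H\ge F_*(2y-1)$ on $(0,1)$, and $M\ge\frac34F_*$ at the crest. From then on
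\[
\Lambda\ge F_*-\frac{25}{72F_*}.
\]
As long as $B\le F_*$, all four variables are at most $F_*$, and therefore $B\ge F_*-13/(72F_*)\ge0.365$.

We show that $B$ never reaches $F_*$. It increases only on intervals where $f<0$. By \eqref{signs}, at the start of such an interval $B_1:=B<G<F=M$. During the interval $G\ge B_1$, and $3F-2B_1-M$ stays positive, since its derivative is at least $-3$ times itself. In particular $M>B_1$. Using $dB=-dM/(6F^2)$ we find
\[
B-B_1\le\int_0^{F_*-B_1}\frac{dx}{6(B_1+x/3)^2}=\frac{F_*-B_1}{2B_1(2B_1+F_*)}<F_*-B_1,
\]
because $0.73\cdot1.375>1$. So the orbit stays in a compact set and converges, and the bounds on $B$ pass to the limit.
\end{proof}

\subsection{Proof of Theorem \ref{connect}}\label{sec:crests}
Near the parabola $c$, the crests of $W(c)$ form a curve issuing from it. We parametrize this curve by $\tau$ near $-\infty$, in such a way that the crest following $\tau$ is $\tau+1$. The same rule prolongs it to a continuous curve on a maximal interval $(-\infty,\tau^*)$.

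We claim that some crest $\tau_1$ is higher than $0.69$ and has an orbit which tends to a parabola $c'\ge0.69$. If some crest of the curve is higher than $0.9$, this follows from Lemma~\ref{trap}. Suppose that none is. Then $\tau^*=\infty$. Otherwise the orbit of $\tau^*-1$ would have no later crest, so $F$ would exceed $1$ on it by Lemma~\ref{relax}, and the same would happen on nearby orbits before their next crest. Hence $F\le0.9$ on all of $W(c)$. Lemma~\ref{rebound} of the appendix now gives an orbit on which $\Phi$ becomes positive. Its limit satisfies $2c'^2>1$, and any late crest proves the claim.

Let $\tau_0$ be the last parameter before $\tau_1$ at which the crest has height $0.645$. Lemma~\ref{trap} applies on $[\tau_0,\tau_1]$. The limits satisfy $c_\tau^{-2}<60$, so they lie on the attracting part of the line of parabolas and depend continuously on $\tau$. The tangency follows from \eqref{tangent}. \qed

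\section{A slow problem in the complex plane}\label{sec:slow}

We now take $\eta>0$ and $\kappa\ge0$ as small parameters, and set
\begin{equation}\label{param}
n=2+\frac{\kappa\eta}{12},\qquad \gamma=\frac{4-\eta}n .
\end{equation}
Let $z=y^4/H^n$, $k=yH'/H$ and $u=4-nk$. Equation \eqref{prof} reads
\[
\Big(\frac d{ds}+(n+1)k-3\Big)\Big(\ddot k+3(k-1)\dot k+k(k-1)(k-2)\Big)+z(k-\gamma)=0,
\]
that is,
\begin{equation}\label{ueq}
\dot z=zu,\qquad \dddot u+6\ddot u+11\dot u+(6+z)u=\eta(z-\kappa)+\mathcal N .
\end{equation}
Here $\mathcal N$ is a polynomial in $U=(u,\dot u,\ddot u)$ which is $O(|U|^2+\eta^2)$ near zero. Each of its monomials contains at most two derivatives. For $\eta=0$, \eqref{ueq} is \eqref{chain} in other coordinates.

Slow solutions have $u\approx\eta g$, where $g=(z-\kappa)/(z+6)$. The corresponding slow variable is
\[
\sigma(z)=\log(z-\kappa)+\frac6\kappa\log\Big(1-\frac\kappa z\Big),\qquad d\sigma=\frac{dz}{zg},
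\]
with $\sigma=\log z-6/z$ if $\kappa=0$. This is a Schwarz--Christoffel map. It sends $\C\setminus(-\infty,\kappa]$ conformally onto the strip $|\im\sigma|<\pi(1+6/\kappa)$ slit along $\sigma_f+[0,\infty)$ and its conjugate. Here $\sigma_f=\sigma(-6+i0)$ and $\im\sigma_f=\pi$.

Let $\Gamma$ be the segment of direction $e^{i\pi/3}$ which joins a real point $\sigma_0=\sigma(z_0)$ to $\sigma_f$. We shall see that $6<z_0<12$. The roots \eqref{roots} extend holomorphically to $\C\setminus(-\infty,z_c]$, and $\nu_1(-6+i0)=0$. We define
\begin{equation}\label{I}
I_\kappa(z)=\int_{-6}^z\nu_1\,d\sigma,
\end{equation}
along a path in the upper half plane. Finally we introduce coordinates $\xi=(\xi_1,\xi_2,\xi_3)$ by
\[
U=\eta g\Big((1,0,0)+\sum_j\xi_j\,(1,\nu_j,\nu_j^2)\Big).
\]
Real solutions have $\xi_2=\overline{\xi_1}$ and $\xi_3\in\R$ for real $z>z_c$.

\begin{theo}[\bf Exponentially small splitting]\label{split}
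For $\kappa$ and $\eta$ small, the following objects exist and depend continuously on $(\kappa,\eta)$.

{\bf Part 1.} An even solution of \eqref{prof} with $H(0)=1$ which stays positive until it has crossed $1\le z\le z_0$. During the crossing, its coordinates $\xi^-$ are $O(\eta)$.

{\bf Part 2.} For each $p$ in a fixed neighborhood of $0\in\R$, an admissible solution $\xi^+(\cdot\,;p)$ on $z\ge z_0$ with $\xi_3^+(z_0)=p$. It is uniformly as small as we wish, and it is $O(\eta)$ locally uniformly in $z>z_0$. The function $\Xi(p)=\xi_1^+(z_0;p)$ has Lipschitz constant at most $1/2$.

{\bf Part 3.} The number $S=\xi_1^-(z_0)-\Xi(\xi_3^-(z_0))$. It is not zero, and a continuous branch of its logarithm satisfies
\[
\eta\log S\to I_\kappa(z_0)\qquad\text{as }\eta\to0,\ \text{uniformly in }\kappa .
\]
\end{theo}

\subsection{Directions of growth and decay}
Let $R$ be a large constant and $\sigma_1=\sigma_f-R\eta^{2/3}e^{i\pi/3}\in\Gamma$. We use two closed convex regions, both symmetric about the real axis. The upper boundary of $\D^+$ is $[\sigma_0,\sigma_1]$ followed by $\sigma_1+[0,\infty)$. The region $\D^-$ is the trapezoid over $\sigma(1)\le\re\sigma\le\re\sigma_1$ whose upper edge has slope $-1$ and ends at $\re\sigma_1+i\pi$. Both regions contain $[\sigma_0,\sigma_1]$.

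\begin{lemm}\label{dir}
There is $c>0$ such that the following hold for small $\kappa$ and $R\eta^{2/3}$.
\begin{itemize}
\item[(a)] $\re\nu_3\le-c|\nu_3|$ on $\D^\pm$.
\item[(b)] $\im\nu_1\le-c|\nu_1|$ on $\D^-$ and on the lower half of $\D^+$.
\item[(c)] $\re(e^{-i\pi/4}\nu_1)\le-c|\nu_1|$ on the upper edge of $\D^-$.
\item[(d)] $\re(e^{i\pi/3}\nu_1)\ge c|\nu_1|$ on the upper half of $\D^+$, and $\re\nu_1\ge c|\nu_1|$ on $\sigma_1+[0,\infty)$.
\item[(e)] $\re(e^{i\pi/3}\nu_j)\le-c|\nu_j|$ on $\Gamma$ for $j=2,3$.
\end{itemize}
\end{lemm}
\begin{proof}
Near $\sigma_f$ we have
\begin{equation}\label{local}
\nu_1\sim-\frac{z+6}{11},\qquad \sigma-\sigma_f\sim\frac{(z+6)^2}{12(6+\kappa)},\qquad \nu_{2,3}\to-3\pm i\sqrt2 .
\end{equation}
So $\arg\nu_1=\frac12\arg(\sigma-\sigma_f)+o(1)$, with the last argument taken in $[-2\pi,0]$. At infinity the roots behave like the cube roots of $-z$, and $\arg\nu_1=\frac13(\arg z-\pi)+o(1)$. This gives all the claims near $\sigma_f$, $\overline{\sigma_f}$ and infinity. By compactness it remains to check the strict signs for $\kappa=0$ and $\sigma_1=\sigma_f$.

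Write $\mu=\nu+2$, so that $z=\mu-\mu^3$. For $\im z>0$ there is one root in each of the three components of $\{\im(\mu-\mu^3)>0\}$. Hence $\re\mu_3<0<\re\mu_1$ there, which gives (a). The root $\nu_1$ is real only on the upper side of the cut and on $[-z_c,z_c]$, which gives (b). If $|z|<6$, all roots of \eqref{char} have negative real part. For $z=|z|e^{i\phi}$ we have $\im\sigma=\phi+6\sin\phi/|z|$. So $|z|<6$ on the upper edge of $\D^-$, away from $\sigma_f$. Together with (b) this gives (c).

For $z=-6\rho e^{-i\psi}$ with $0<\psi\le\pi$,
\[
2\im\big(e^{-i\pi/3}(\sigma-\sigma_f)\big)=\tfrac2\rho\sin(\psi-\tfrac\pi3)-\psi+\sqrt3\,(1-\log\rho).
\]
This is positive for $\rho=1$ and negative for $\rho=2$. Hence, apart from $\sigma_f$ and its conjugate, $\Gamma$ lies in $6<|z|<12$ and $\D^+$ lies in $|z|>6$.

The real parts in (e) and in the first half of (d) vanish only if $\nu=-te^{i\pi/6}$ with $t$ real. In that case
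\[
\im z=t\big(t^2-3\sqrt3\,t+\tfrac{11}2\big),\qquad \re z=-3t^2+\tfrac{11\sqrt3}2t-6 .
\]
So $\im z\ge0$ forces either $0\le t\le\frac12(3\sqrt3-\sqrt5)$ or $t\ge\frac12(3\sqrt3+\sqrt5)$. In the first case $|\nu+j|<j$ for $j=1,2,3$ and $t>0$, and so $|z|<6$. In the second case $\re z<-12$ and $\re\mu<0$. Neither case can occur in (d) or (e), so the signs are those found near $\sigma_f$. Finally $\nu_1>0$ on the upper side of $z<-6$.
\end{proof}

\subsection{The two slow solutions}
Put $x_0=\xi_1+\xi_2+\xi_3$. Then $\dot\sigma=\eta(1+x_0)$, and \eqref{ueq} becomes
\begin{equation}\label{xi}
\eta\frac{d\xi_j}{d\sigma}=\nu_j\Big(\frac{\xi_j}{1+x_0}+r_j(\sigma,\xi)\Big),\qquad |\nu_jr_j|\le C\eta\big(1+|z+6|^{-2}\big).
\end{equation}
The $r_j$ are holomorphic for $\sigma\in\D^\pm$ and $|\xi|\le1/6$. They collect three contributions.
\begin{itemize}
\item Differentiating $g$ gives the components of $-\eta zg'(z)\,U/(\eta g)$ in the eigenbasis.
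\item Differentiating the eigenvectors gives $O(\eta|g|)$.
\item The term $\mathcal N/(\eta g)$ also gives $O(\eta|g|)$. For large $z$, its growth $|z|^{2/3}$ is cancelled by the projection on the eigenbasis.
\end{itemize}
By \eqref{local}, $|r_j|\le CR^{-3/2}$ for small $\eta$. Cauchy's estimate gives the same bound for $\p_\xi r_j$. Thus \eqref{xi} has the form $\eta\,d\xi_j/d\sigma=\nu_j(\xi_j+f_j)$, with
\[
|f_j|\le C(|\xi|^2+R^{-3/2}),\qquad |\p_\xi f_j|\le C(|\xi|+R^{-3/2}).
\]
Along a path on which $\re(\nu_jd\sigma)\le-c|\nu_jd\sigma|$, variation of constants gives
\begin{equation}\label{voc}
|\xi_j|\le|\xi_j(\text{initial point})|+c^{-1}\sup|f_j| .
\end{equation}
We also note that a small holomorphic solution is $O(\eta)$ on compact subsets of the interior of its domain, away from $\sigma_f$ and $\overline{\sigma_f}$. This follows from \eqref{xi} and Cauchy's estimate for $d\xi/d\sigma$.

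\begin{proof}[Proof of Part 1]
Take $H(0)=1$, $H'(0)=H'''(0)=0$ and $H''(0)=2B_0$, with $B_0$ large and fixed. When $\eta=0$ we have $\Lambda\ge B_0$, so all four variables of \eqref{chain} are at least $B_0$. Then $z\le B_0^{-2}$, system \eqref{abf} is exponentially stable, and the orbit converges to a parabola. We take $\kappa$ much smaller than the limiting value of $z$.

For small $\eta$ the orbit enters a small neighborhood of this parabola. There $U-(\eta g,0,0)$ decays exponentially until it is $O(\eta^2)$, and afterwards $z$ increases. Hence $U=(\eta g,0,0)+O(\eta^2)$ at $z=2B_0^{-2}$.

From that point we continue the solution along the segments which join it to the left side of $\D^-$. For large $B_0$ these segments are almost horizontal, and the roots satisfy $\re\nu_j\le-c$ on them. The linear part is therefore slowly varying and uniformly stable along each segment. We obtain $\xi^-=O(\eta)$ on the left side of $\D^-$.

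By Lemma~\ref{dir}(a)--(c), every point of $\D^-$ is reached from the left side by paths to which \eqref{voc} applies. For $\xi_1$ we follow the upper edge and then go down vertically. For $\xi_2$ we use the conjugate paths, and for $\xi_3$ horizontal ones. A continuity argument in $\re\sigma$ shows that $\xi^-$ extends to $\D^-$, with $|\xi^-|\le CR^{-3/2}$.
\end{proof}

\begin{proof}[Proof of Part 2]
On $\D^+$ we write \eqref{xi} as a system of integral equations. We integrate $\xi_1$ from infinity along the upper horizontal edge, then in the direction $-e^{i\pi/3}$, and, below the real axis, vertically down. For $\xi_2$ we use the conjugate paths. We integrate $\xi_3$ from $\xi_3(\sigma_0)=p$ along $\Gamma$ or its conjugate, and then to the right. By Cauchy's theorem the integrals define holomorphic functions.

Let $|p|\le R^{-3/2}$. By Lemma~\ref{dir} and \eqref{voc}, the resulting map is a contraction on a ball of radius $CR^{-3/2}$ in the space of bounded holomorphic functions. Its fixed point is a real solution, by symmetry and uniqueness. Since $p$ enters $\xi_1$ only through $f_1$, the Lipschitz constant of $\Xi$ is $O(R^{-3/2})$.

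On the real axis $\dot\sigma\ge\eta/2$, so $z$ grows exponentially in $s$. The functions $u$ and $x_0$ are bounded and holomorphic in a half strip, so all $s$-derivatives of $u$ are bounded. Then \eqref{ueq} gives $u-\eta=O(1/z)$, that is, $yH'/H=\gamma+O(1/z)$. This proves \eqref{adm}.
\end{proof}

\subsection{Proof of Part 3}
Take $p=\xi_3^-(\sigma_0)$ and let $\Delta=\xi^--\xi^+$.

{\bf Step 1.} (The solutions differ near $\sigma_f$). Put $z+6=(66(6+\kappa)\eta)^{1/3}\zeta$ and let $\eta\to0$. In the interior of the rescaled regions, Cauchy's estimate and \eqref{xi} give $\xi_2^\pm,\xi_3^\pm\to0$. By \eqref{xi}, $d\xi_1^\pm/d\zeta$ is locally bounded up to the boundary. So $\xi_1^\pm$ converge locally uniformly along subsequences. Only the first contribution to $r_1$ survives, and in the limit $V=(1+\xi_1)/\zeta$ solves
\[
V\,\frac{dV}{d\zeta}=1-\zeta V .
\]
With $t=V+\zeta^2/2$ this becomes the Riccati equation $d\zeta/dt=t-\zeta^2/2$. Hence $\zeta=2\mathcal A'(t)/\mathcal A(t)$, where $\mathcal A$ solves the Airy equation $\mathcal A''=t\mathcal A/2$.

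Along rays in the rescaled regions, $t\sim\zeta^2/2$ and $\log\mathcal A\sim\zeta^3/6$. The region coming from $\D^-$ contains the ends of the rays $3\pi/8<\arg\zeta<\pi/2$. So $\mathcal A^-$ is the solution which decays in the sector $\pi/3<\arg t<\pi$. The region coming from $\D^+$ contains the ends of the rays $5\pi/6<\arg\zeta<\pi$. So $\mathcal A^+$ is the solution which decays in $|\arg t|<\pi/3$.

Each of these is unique up to a factor, and they are linearly independent. The limits $V^\pm$ are therefore unique and distinct. Since they solve the same first order equation, they differ at every common point. We conclude that $\Delta_1(\sigma_1)$ converges uniformly to a continuous nonvanishing function of $\kappa$.

{\bf Step 2.} (Transport along $\Gamma$). The difference solves a linear system
\[
\eta\frac{d\Delta_j}{d\sigma}=\nu_j\Big(\Delta_j+\sum_lE_{jl}\Delta_l\Big),\qquad |E_{jl}|\le CR^{-3/2}.
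\]
At $\sigma_0$ it equals $(S,\overline S,0)$, so $S\ne0$ by Step 1. By Lemma~\ref{dir}(d),(e), the cone $|\Delta_2|,|\Delta_3|\le|\Delta_1|$ is preserved from $\sigma_0$ to $\sigma_1$, and $|\Delta_1|$ grows at a rate comparable to $|\nu_1|/\eta$.

It follows that $\Delta\to0$ at each fixed point of $\Gamma\setminus\{\sigma_f\}$. At such a point $\xi^-\to0$ as well, and therefore $E_{jl}\to0$. Dominated convergence gives
\[
\eta\log S=\eta\log\Delta_1(\sigma_1)-\int_{\sigma_0}^{\sigma_1}\nu_1\,d\sigma+o(1)\to I_\kappa(z_0).
\]
This completes the proof of Theorem~\ref{split}. \qed

\section{Proof of Theorem \ref{profiles}}

By \eqref{roots}, $\re I_\kappa$ decreases on $(1,60)$ and increases on $(60,\infty)$.

\begin{lemm}\label{numbers}
For small $\kappa$, $\re I_\kappa$ has two zeros $z_\pm(\kappa)$ in $(1,\infty)$, and
\[
0.645<z_-^{-1/2}<0.651,\qquad z_+^{-1/2}<0.027 .
\]
Let $\theta_\pm(\kappa)=\im I_\kappa(z_\pm)$. Then $-23<\theta_+<-22$, and $\theta_-/\theta_+$ is strictly monotone in $\kappa$.
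\end{lemm}
\begin{proof}
In the variable $\mu=\nu_1+2$ the integrand of \eqref{I} is rational. With principal logarithms,
\begin{align*}
I_0&=\nu_1\Big(3-\frac6z\Big)+4\log\frac\mu2-4\log(\mu-1)-6\log\frac{\mu+1}3,\\
J:=\p_\kappa I_\kappa\big|_{\kappa=0}&=-\nu_1\Big(\frac1z+\frac3{z^2}\Big)+Q(\mu)-Q(2),
\end{align*}
where
\[
Q(\mu)=\log\mu-\tfrac{11}4\log(\mu-1)+\tfrac74\log(\mu+1)-\frac3\mu-\frac{3\mu}{2(\mu^2-1)} .
\]
For $z=m^3-m$ this gives
\[
\re I_0=\Big(\frac m2-2\Big)\Big(3-\frac6z\Big)+2\log\frac{m+1}{4m}-3\log\frac{m(m+1)}9 .
\]
This exceeds $0.02$ at $m=1.58$ and at $m=11.2$. It is below $-0.02$ at $m=1.585$ and at $m=11.15$. Hence $2.364<z_-<2.397$ and $1375<z_+<1394$.

Implicit differentiation gives $\theta_\pm'(0)=\im J-\re J\,\im\nu_1/\re\nu_1$, evaluated at $z_\pm$. On the two intervals of $m$ just found, the formulas yield
\[
6<\theta_-<6.3,\quad 0.6<\theta_-'<0.7,\qquad -23<\theta_+<-22,\quad -0.35<\theta_+'<-0.28 .
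\]
Thus $\theta_-'/\theta_->0.09>0.02>\theta_+'/\theta_+$ at $\kappa=0$.
\end{proof}

We now follow the even solution of Theorem~\ref{split} beyond $z_0$. All limits below are taken as $\eta\to0$ and are uniform in the other parameters.

{\bf Step 1.} (Motion near a slow solution). Let $U^*(z)$ be one of the real solutions $\xi^\pm$, viewed as a graph over a compact interval of $z$. Then $U^*=O(\eta)$, and $dU^*/dz=O(\eta+|\xi^\pm|)$ by \eqref{xi}. For another real solution, let $\alpha_j$ be the coordinates of $U-U^*(z)$ in the basis $(1,\nu_j,\nu_j^2)$. Subtracting the equations, we find
\begin{equation}\label{alpha}
\dot\alpha_j=\nu_j(z)\alpha_j+O\big(\eta+|\xi^\pm|+|\alpha|\big)|\alpha|,\qquad \dot\sigma=\eta\big(1+O(|\xi^\pm|)\big)+O(|\alpha|).
\end{equation}
So the cone $|\alpha_3|\le|\alpha_1|$ is preserved as long as $|\alpha_1|\le d$, where $d$ is a small fixed number.

{\bf Step 2.} (Leaving the first parabola). We apply Step 1 with $U^*$ given by $\xi^+(\cdot\,;\xi_3^-(z_0))$. At $z_0$ we have $\alpha_1=\eta gS$ and $\alpha_3=0$. While $|\alpha_1|\le\eta^2$, the variable $z$ increases, and \eqref{alpha} and Theorem~\ref{split} give
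\[
\eta\log\alpha_1=I_\kappa(z)+o(1).
\]
Hence $|\alpha_1|$ reaches $\eta^2$ at $z=z_++o(1)$. After that it grows exponentially in $s$, and it reaches $d$ within a time $O(|\log\eta|)$. During this time $z=z_++O(|\alpha_1|)+o(1)$.

The argument $\varphi(\kappa,\eta)$ of $\alpha_1$ at this exit time is therefore continuous, and
\begin{equation}\label{phase}
\eta\varphi\to\theta_+(\kappa).
\end{equation}
Moreover, the exit point is $o(1)$-close to the point of the local unstable manifold of the parabola $z_+^{-1/2}$ at which $\alpha_1=de^{i\varphi}$. Indeed, every limit of exit points has a backward orbit which stays near this parabola and converges to it.

{\bf Step 3.} (Reaching the second parabola). By Theorem~\ref{connect} and Lemma~\ref{numbers}, there is a compact interval $\mathcal J$ of phases with the following properties, first for $\kappa=0$ and then, by continuity, for small $\kappa$.
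\begin{itemize}
\item For $\varphi\in\mathcal J$, the orbit of \eqref{chain} with exit phase $\varphi$ converges, tangentially to the complex eigenplane, to a parabola with $z=z_\infty(\kappa,\varphi)\in(2,3)$.
\item The function $z_\infty$ is continuous, and $z_\infty-z_-$ has opposite strict signs at the two ends of $\mathcal J$.
\end{itemize}
Fix small numbers $0<\kappa_1<\kappa_2$. For a large integer $N$ let
\[
\mathcal R_N=[\kappa_1,\kappa_2]\times[1/N,10/N],\qquad \mathcal S_N=\{(\kappa,\eta)\in\mathcal R_N:\ \varphi+2\pi N\in\mathcal J\}.
\]
For parameters in $\mathcal S_N$, the solution follows the limiting orbit for any fixed time. It thus enters an arbitrarily small neighborhood of the parabola with $z=z_\infty$, inside the cone $|\alpha_3|\le|\alpha_1|$. On entry, $\log\alpha_1$ has a continuous branch which is bounded independently of $N$.

We apply Step 1 again, now with $U^*$ given by $\xi^-$. The amplitude falls to $\eta^2$ in a time $O(|\log\eta|)$, and then $z$ increases to $z_0$ for the second time. Since the neighborhood was arbitrary, on arrival
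\[
\eta\log\alpha_1=I_\kappa(z_0)-I_\kappa(z_\infty)+o(1).
\]
Let $\xi$ be the coordinates on arrival, and write $\xi_1-\Xi(\xi_3)=S+S'$. The cone condition and the Lipschitz bound on $\Xi$ give $|\eta gS'/\alpha_1-1|\le1/2$. Hence there is a continuous branch $L=\log(-S'/S)$ on $\mathcal S_N$ with
\begin{equation}\label{L}
\eta L=-I_\kappa(z_\infty)+o(1).
\end{equation}

{\bf Step 4.} (Cancellation). By \eqref{phase}, $\varphi+2\pi N$ lies below $\mathcal J$ on the side $\eta=1/N$ of $\mathcal R_N$, and above $\mathcal J$ on the side $\eta=10/N$. By \eqref{L}, $\re L$ has opposite signs at the two ends of $\mathcal J$. So the compact set $\{\re L=0\}\subset\mathcal S_N$ separates these two sides of the rectangle. It therefore contains a connected set which joins $\kappa=\kappa_1$ to $\kappa=\kappa_2$.

On this set $z_\infty=z_-(\kappa)+o(1)$ and $2\pi N\eta=-\theta_+(\kappa)+o(1)$. Consequently
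\[
\frac{\im L}{2\pi N}=\frac{\theta_-(\kappa)}{\theta_+(\kappa)}+o(1).
\]
By Lemma~\ref{numbers}, $\im L$ varies by more than $2\pi$ on the connected set when $N$ is large. At some point $L\in2\pi i\mathbb Z$, that is, $S+S'=0$.

For these parameters the even solution coincides with $\xi^+(\cdot\,;\xi_3)$ from its second arrival at $z_0$ onwards. It is therefore global, positive and admissible. By \eqref{param}, $n>2$ and $n\gamma<4$, and $n,\gamma\to2$ as $N\to\infty$. \qed

\section{Proof of Theorem \ref{main}}

Now $n,\gamma,H$ are fixed. We place the singular time at $t=0$ and start at some $t_0<0$.

{\bf Step 1.} (The perturbation equation). Let $h_*=\lambda^\gamma H(x/\lambda)$ and $\rho=(x^2+\lambda^2)^{1/2}$. By \eqref{adm} and the equation, $h_*$ is comparable to $\rho^\gamma$ and $|\p_t^l\p_x^kh_*|\le C_{k,l}\,\rho^{\gamma-k-l\eta}$. In particular $h_*$ is smooth up to $t=0$ for $x\ne0$.

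Let $\chi$ be an even cutoff function, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. On $\T$ we set
\[
\bar h=\chi h_*+1-\chi+t\,q(x).
\]
The smooth function $q$, supported in $1\le|x|\le2$, is chosen so that $\bar h$ satisfies \eqref{tfe} there at $t=0$. For $h=\bar h(1+\phi)$ the equation becomes
\[
\p_t\phi+\mathcal L\phi=\mathcal Q(\phi)+f .
\]
Here $\mathcal L$ is linear, $\mathcal Q$ is at least quadratic, and $f$ is smooth, supported in $1\le|x|\le2$, and zero at $t=0$.

We measure functions on backward cylinders of width $\rho$ and duration $\rho^\eta$, cut at the initial time and rescaled to unit size. On these cylinders $\p_t+\mathcal L$ is uniformly parabolic, with uniformly smooth coefficients. Let $\|\phi\|_Q$ be the rescaled parabolic H\"older norm of order $4+\frac12$ on a cylinder $Q$. Suppose that $Q$ starts at time $t'$ and has rescaled duration $\ell\le1$, and let $Q'$ have the same duration and half the width. The local Schauder estimate with initial data \cite{Sol65} gives
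\begin{equation}\label{schauder}
\|\phi\|_{Q'}\le C\Big(\|\phi(t')\|_{C^{4,1/2}}+\ell\,\|\phi\|_Q+\|\rho^\eta(\p_t+\mathcal L)\phi\|_{C^{1/2,1/8}(Q)}\Big).
\end{equation}
All norms here are rescaled, and $C$ does not depend on $\ell$. We have bounded the usual term $\sup_Q|\phi|$ by its initial value plus $\ell$ times the time derivative.

Let $\mathcal E$ be the supremum of $\|\phi\|_Q$ over all cylinders up to a given time. Let $\mathcal E_R$ be the same supremum restricted to $|x|\le4R\lambda$. Once $|x|\ge R\lambda$, the remaining rescaled time is $O(R^{-\eta})$. For initial data supported in $|x|\le R\lambda(t_0)$, \eqref{schauder} therefore gives, as long as $\mathcal E$ is small,
\begin{equation}\label{far}
\mathcal E\le C\big(\mathcal E_R+R^{-\eta}\mathcal E+\mathcal E^2+|t_0|^{1/2}\big).
\end{equation}

{\bf Step 2.} (The linear flow on the line). Let $\mathcal B$ be the closure of the even functions in $C_0^\infty(\R)$ for the following norm: the supremum over $y$ of $\langle y\rangle^{-1}$ times the rescaled $C^{4,1/2}$ norm on the interval of length $\langle y\rangle$ centered at $y$.

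Consider the linear equation on $\R$, with $h_*$ in place of $\bar h$, between the times $\lambda=1$ and $\lambda=1/D$. Multiplying \eqref{schauder} by the weight and using short time steps, we see that the Cauchy problem is well posed in these weighted norms, also with a right hand side. Let $\mathcal T\phi_0(y)$ be the final value, at $x=y/D$, of the solution with data $\phi_0$ and no right hand side.

For $|x|$ large, depending on $D$, the term $\ell\|\phi\|_Q$ in \eqref{schauder} is negligible. So outside a bounded interval $\mathcal T$ has norm at most $C/D$, where $C$ does not depend on $D$; the factor $1/D$ comes from the weight. On a bounded interval $\mathcal T$ is compact, by parabolic smoothing. We fix $D>4$ so large that the essential spectral radius of $\mathcal T$ is less than $1/4$.

Choose $\vartheta\in(1/4,1/2)$ so that the circle of radius $\vartheta$ misses the spectrum. Let $\Pi$ be the spectral projection for the exterior of this circle; it has finite rank. There are $\omega>0$ and an equivalent norm, with $\|v\|=\max(\|\Pi v\|,\|v-\Pi v\|)$, such that
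\[
\|\mathcal Tv\|\ge(\vartheta+2\omega)\|v\|\ \text{ on }\operatorname{ran}\Pi,\qquad \|\mathcal Tv\|\le(\vartheta-2\omega)\|v\|\ \text{ on }\ker\Pi .
\]
By density there is a space $E$ of even $C_0^\infty$ functions which $\Pi$ maps isometrically onto $\operatorname{ran}\Pi$.

{\bf Step 3.} (Choice of the data). Define $t_j$ by $\lambda(t_j)=\lambda_j:=\lambda_0D^{-j}$, and let $r_j=r_0\vartheta^j$. We take $\phi(x,t_0)=v_0(x/\lambda_0)$ with $v_0\in E$ and $\|v_0\|\le r_0$. Let $v_j(y)$ be the value of $\chi(2x)\phi(x,t_j)$ at $x=\lambda_jy$.

Assume that $\mathcal E\le\eps$. The function $\chi(2x)\phi$ solves the linear equation of Step 2 with a right hand side. On $|x|\le\frac12$ this right hand side is $\mathcal Q(\phi)$, which is bounded by $C\eps$ times the weighted norm. On $\frac12\le|x|\le1$ its weighted norm is $O(\eps\lambda_j)$. For small $\eps$, the weighted norm on $[t_j,t_{j+1}]$ is thus at most $C(\|v_j\|+\lambda_j)$, and
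\[
\|v_{j+1}-\mathcal Tv_j\|\le C\eps(\|v_j\|+\lambda_j).
\]
We choose, in this order, $\eps$ small, $R$ large, $r_0$ small, and $\lambda_0\le r_0$ small. Suppose that $\|v_i\|\le r_i$ for $i\le j$. Then $\mathcal E_R\le CRr_0$ up to $t_{j+1}$, and \eqref{far} improves the assumption to $\mathcal E\le\eps/2$. By continuity the solution exists up to $t_{j+1}$, and
\begin{equation}\label{step}
\|v_{j+1}-\mathcal Tv_j\|\le\omega r_j .
\end{equation}
In particular $\|v_{j+1}-\Pi v_{j+1}\|\le r_{j+1}$.

Let $O_j\subset E$ be the open set of data for which $\|\Pi v_i\|<r_i$ for all $i\le j$. By \eqref{step}, $\|\Pi v_j\|=r_j$ implies $\|\Pi v_{j+1}\|>r_{j+1}$. Hence $\overline{O_{j+1}}\subset O_j$, and $\|\Pi v_j\|=r_j$ on $\p O_j$. On $\p O_j$ the segment from $\Pi v_{j+1}$ to $\mathcal T\Pi v_j$ avoids zero. Homotopy and excision give
\[
\deg(\Pi v_{j+1},O_{j+1},0)=\pm\deg(\Pi v_j,O_j,0)=\pm1 .
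\]
So all the sets $O_j$ are nonempty, and they have a common point.

For this datum the solution is smooth on $[t_0,0)$ and $|\phi|\le\eps$. Since $r_j\to0$, we also have $\phi(\lambda y,t)\to0$ locally uniformly. A translation in time completes the proof. \qed

\appendix
\section{A strong rebound}

\begin{lemm}\label{rebound}
Let $0<c\le0.027$, and suppose that $F\le0.9$ on $W(c)$. Then $\Phi>0$ somewhere on $W(c)$.
\end{lemm}
\begin{proof}
By Lemma~\ref{relax}, the curve of crests of Section~\ref{sec:crests} is defined for all $\tau$, and it reaches heights above $0.05$. We select a crest, show that the trough after it is deep, and estimate the dissipation after the trough. The notation is local to this proof. Let
\[
v=q^3=\frac FM,\quad k=\frac{2b}{M^{1/3}},\quad \zeta=\frac Z{y^2M^{2/3}},\quad \delta=M^{2/3},\quad \eps=\delta v^2,\quad m=1-\frac1v .
\]
In Steps 1--3 a prime denotes $FM^{-1/3}d/ds$. System \eqref{chain} becomes
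\[
(\log v)'=k-3\eps m,\qquad k'=\zeta+\tfrac12k^2-\eps k,\qquad \zeta'=1-v-2\eps\zeta,\qquad (\log M)'=3\eps m,
\]
and $\eps'=\eps(2k-4\eps m)$.

{\bf Step 1.} (Two barriers). Suppose that $F\le0.05$ and $v\le3/2$ on the whole past of a point of $W(c)$. Then $\eps\le0.136q^4\le0.234$ for $v\ge1$, and $\eps\le0.136q^6$ for $v\le1$. We claim that, with $d=q-1$ and $k_-=\min(k,0)$,
\begin{align}
L&:=\zeta+\tfrac12k^2-k+(1+\eps)(v-1)+0.05>0,\label{lower}\\
U&:=\zeta+\tfrac16k_-^2-k+3(1+\eps)d-0.005<0.\label{upper}
\end{align}
Both inequalities hold as $s\to-\infty$.

Where $L=0$,
\[
L'=k^2+k\big(2\eps(v-1)-0.05\big)-\eps^2(v-1)(1+4m)+0.05(1+2\eps).
\]
For $v\ge1$ the terms containing $k$ sum to at least $-0.0085$, and the others to at least $0.05+0.1\eps-\frac76\eps^2>0.009$. For $v\le1$ the corresponding bounds are $-0.003$ and $0.04$. So $L'>0$.

Where $U=0$, we have $U'\le A_0+A_1-0.005$, with
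\[
A_0=-d^2\Big(q+2-3\eps(1+\eps)\frac{2q+1}{q^2}\Big)-3\eps^2d(1+4m),\qquad
A_1=\begin{cases}(1+7\eps)dk-\frac12k^2,&k\ge0,\\ 6\eps dk+\frac19k^3,&k\le0.\end{cases}
\]
For $v\ge1$ we have $d\le0.1448$ and $m\ge2.3d$. The bracket in $A_0$ is at least $0.829$, and $A_1\le\frac12(1+7\eps)^2d^2$. Using also $3d\ge20.7d^2$, we get
\[
A_0+A_1\le d^2(-0.329+7\eps-23.8\eps^2)<0.004 .
\]
For $v\le1$ the bracket is at least $1.6$, and $A_1\le\frac29(18\eps|d|)^{3/2}\le0.122|d|$. Hence
\[
A_0+A_1\le0.178|d|-1.6d^2<0.005 .
\]
So $U'<0$, and the claim is proved.

{\bf Step 2.} (A crest with $v=4/3$). Take the first crest on the curve at which one of the following occurs: $v=4/3$ at the crest; $F=0.05$ at the crest; the supremum of $v$ over its past equals $3/2$. Step 1 applies up to this crest. We exclude the last two events.

Suppose that $v$ has a maximum equal to $3/2$. At that point $k=\eps\in(0,0.234]$. Afterwards, while $k\ge0$ and $v\ge4/3$, \eqref{upper} gives
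\[
k'\le k(1+\tfrac12k-\eps)-0.296(1+\eps)<0,\qquad (\log v)'\ge k-\eps .
\]
Before $k$ vanishes, $\log v$ therefore decreases by at most
\[
\int_0^{0.234}\frac{0.234-k}{0.365-k}\,dk<0.11<\log\frac98 .
\]
So the next crest has $v>4/3$, contrary to our choice.

To exclude the second event, let $r=1/v$ and
\[
E=\log M+6(BF-G^2)+12Fb+3F^2-(r-1-\log r)-4ab-9b^2+27fa-108fb+189f^2 .
\]
A computation with \eqref{abf} gives
\[
\dot E=-4(a-6b+27f)^2-\Big(\frac{27-12v}{2F^2}-1782\Big)f^2 .
\]
This is nonpositive for $v\le3/2$ and $F\le0.05$. Hence $E\le\log c+3c^2$. At the crest $b=0$ and $2Fa=\delta\zeta$, so by \eqref{lower}
\[
\log\frac{rF}c\le\delta\big((1+\eps)(v-1)+0.05\big)\big(3+\tfrac{27}2m\big)+(r-1-\log r)-189F^2m^2-3(F^2-c^2).
\]
For $F=0.05$ the left side decreases and the right side increases in $v\in[1,4/3]$. At $v=4/3$ the left side exceeds $0.328$ and the right side is less than $0.325$. This is a contradiction.

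We have found a crest with $v=4/3$ and $M<0.0375$.

{\bf Step 3.} (The next trough has $v\le1/2$). The barriers remain valid until the next minimum of $F$. Put
\[
X=3\Big(\frac1q-1\Big),\qquad K=-\frac kq,\qquad \phi=\tfrac38q^2(v-1)=-\tfrac18\,lvX,\qquad l=1+q+q^2 .
\]
At the crest, $K=0$ and $X=X_0=-0.2743\ldots$ For $K\ge0$ and $X\le0.8$, \eqref{upper} gives
\[
X'=K+8\delta\phi,\qquad K'\ge(1-\delta v)K-(1+\delta v^2)X-0.007 .
\]
Let $V=K+\phi$. We show by a continuity argument that $K\ge0$, $\delta\le1/8$ and $V\ge\underline V$ until $X=0.8$. Here $\underline V$ is the piecewise linear function given in the table below.

Under these assumptions $X$ increases. Also $K$ becomes and stays positive: $K'>0$ when $X<-0.007$, and $K\ge\underline V-0.004$ otherwise.

The quotient of the two right hand sides above is nonincreasing in $\delta$ provided that
\[
K^2-(l-v)XK+lX(X+0.007)\ge0 .
\]
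For $X\ge0$ this holds because $(l-v)^2\le4l$. For $X\le-0.007$ all terms are nonnegative. In between, $K>0.3$. So we may take $\delta=1/8$ in the lower bound for $dK/dX$, and we obtain
\[
V\frac{dV}{dX}\ge\alpha V-\beta,\qquad \alpha=1-\frac{v(5v-1)}8,\qquad \beta=\Big(1-\frac v8\Big)\phi+\Big(1+\frac{v^2}8\Big)X+0.007 .
\]
On $[X_0,0.8]$ the function $\alpha$ is concave. The function $\beta$ is convex, since
\[
24\,\frac{d^2\beta}{dX^2}=q^4\big(63.75q^3-42q^4-9q^6-6\big)>0 .
\]
Hence $\alpha\ge\bar\alpha$ and $\beta\le\bar\beta$, where $\bar\alpha$ and $\bar\beta$ interpolate the following values linearly.
\[
\begin{array}{c|cccccccc}
X&X_0&-0.15&0&0.2&0.4&0.6&0.7&0.8\\ \hline
\bar\alpha&0.055&0.295&0.5&0.678&0.790&0.863&0.889&0.910\\
\bar\beta&-0.202&-0.109&0.007&0.172&0.348&0.531&0.625&0.720\\
\underline V&0.15&0.265&0.35&0.42&0.445&0.405&0.335&0.15\\
Y\ge&0.0229&0.0711&0.1235&0.1788&0.2019&0.1665&0.1157&0.0248
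\end{array}
\]
The last row refers to the piecewise cubic function $Y=V(X_0)^2+2\int_{X_0}^X(\bar\alpha\underline V-\bar\beta)$. It exceeds $\underline V^2$ at the nodes. Between the nodes $Y-\underline V^2$ is concave, because half of its second derivative is at most
\[
\underline V\,\frac{d\bar\alpha}{dX}+\frac{\bar\alpha^2}4-\frac{d\bar\beta}{dX}\le0.52+0.21-0.74 .
\]
Thus $V^2\ge Y>\underline V^2$.

Finally, $M$ increases only for $X<0$. There $d\log M/dX\le q\phi/V\le1.101\cdot0.553|X|/0.15$. So $M\le0.0375\,e^{0.153}<8^{-3/2}$. This closes the continuity argument.

At $X=0.8$ we have $v<0.4921$ and $k<0$. While $v\le1/2$ and $k\le0$, we have $(\log v)'\le k+\frac3{32}$, and $k'\ge k+0.45$ by \eqref{lower}. So $\log v$ increases by at most $(3/32)^2/0.7<0.013$ before $k$ vanishes. At the trough, therefore,
\[
r\ge2,\qquad \zeta\ge0.45,\qquad \delta\le1/8 .
\]

{\bf Step 4.} (The rebound). Place the trough at $y=1$, and let $M_0$ and $r$ be the values there. If $r\ge3$, then $\Phi>0$ already. So assume $2\le r<3$. Put
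\[
p=\frac{M_0}H,\qquad \tilde Z=M_0^{-2/3}Z,\qquad M_0^{1/6}w=w_0+x,
\]
where $x=0$ at the trough. Then $0<w_0\le1/(8\sqrt2)$.

While $H$ increases and $p\ge1$, we have $3H\ge M_0$, and so $y^3M-yH\ge y(M_0-H)\ge M_0-H$. Thus $Z$ and $w$ increase, and \eqref{Zw} and \eqref{lyap} give
\[
\frac{dp}{dx}=-\frac{4(w_0+x)}{\tilde Z},\qquad \frac{d\tilde Z^2}{dx}\ge\frac{4(p-1)}{p^{3/2}},\qquad \sqrt{M_0}\,\frac{d\Phi}{dx}=\frac32\,p\tilde Z .
\]
The middle bound is at least $1$ for $1.43\le p\le3$. Let
\[
\underline Z(x)=\sqrt{0.2+\min(x,1/3)},\qquad J(x)=\int_0^x\frac{4(w_0+x')}{\underline Z(x')}\,dx' .
\]
Then $J(1/3)<0.55$ and $J(0.48)<0.95$. By continuity, $\tilde Z\ge\underline Z$ and $p\ge r-J$ on $[0,0.48]$.

Next, $\int_0^{0.48}\underline Z>0.307$. Since $\max\underline Z/\min\underline Z<1.634$, we also have $\int_0^{0.48}\underline ZJ<0.121+0.76w_0$. Adding the value of $\Phi$ at the trough, we find at $x=0.48$
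\[
\sqrt{M_0}\,\Phi\ge\frac{\sqrt r\,(r-3)}2+\frac32\big(0.307r-0.121\big)+\frac32\big(0.45r-0.76\big)w_0 .
\]
The right side increases in $r$, and it exceeds $0.03$ at $r=2$.
\end{proof}

\end{document}
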